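\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Norm}{\mathrm{Norm}}

\title[The Fermat equation over totally real fields]%
{Fermat's Last Theorem over totally real fields for a positive proportion of prime exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a totally real number field. We show that $x^p+y^p+z^p=0$ has no solutions in nonzero $x,y,z\in K$ for a positive proportion of the primes $p$, provided that the degree of $K$ is prime to $3$, or the Galois group of $K$ is doubly transitive, or the degree is odd and a mild condition at $2$ holds. This covers every totally real field of degree at most $5$. Nothing is assumed about the units, the class group or the modular forms of $K$. The proof combines the modular approach with Kummer's congruences and a nonvanishing theorem for the Bernoulli numbers $B_{p-n}$ modulo $p$.
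\end{abstract}

\maketitle

\section{Introduction}\label{sec intro}

The proof of Fermat's Last Theorem \cite{Wiles}, \cite{TW} has led to much work on the equation
\begin{equation}\label{eqn Fermat}
x^p+y^p+z^p=0,\qquad x,y,z\in K,\qquad xyz\neq0,
\end{equation}
where $K$ is a number field and $p\geq5$ is a prime. For totally real $K$ one expects no solutions once $p$ is large in terms of $K$. This is the \emph{asymptotic Fermat conjecture} for $K$. Enough is known about modularity and level lowering to attach to a solution with large $p$ one of finitely many Hilbert newforms. The difficulty is to eliminate these forms. For instance, if $\lambda$ and $1-\lambda$ are both units of $K$, then $Y^2=X(X-1)(X-\lambda)$ has full $2$-torsion and good reduction outside $2$, and the usual comparison of traces of Frobenius cannot tell it apart from a Frey curve. In this paper we study the question whether (\ref{eqn Fermat}) is nevertheless insoluble for infinitely many primes $p$.

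We say that a solution is in the \emph{first case} at a prime $\fp$ of $K$ if $x,y,z$ have the same valuation at $\fp$. Densities are natural densities within the set of all primes, and ``almost all'' allows an exceptional set of density zero.

\subsubsection*{Previously known results.}

Jarvis and Meekin \cite{JM} solved (\ref{eqn Fermat}) over $\Q(\sqrt2)$. Freitas and Siksek \cite{FS} proved the asymptotic conjecture under a condition on the solutions of an $S$-unit equation in $K$, together with an Eichler--Shimura hypothesis for certain fields of even degree. They deduced it for five sixths of the real quadratic fields. Further families are treated in \cite{FKS}, and Freitas and Kraus \cite{FK} have recently reached a set of real quadratic fields of density one. For some individual fields to which these criteria do not apply, the equation has been solved for $p$ in certain congruence classes; see \cite{FS2} for $\Q(\sqrt{17})$ and \cite{CES} for $\Q(\sqrt5)$ and $\Q(\sqrt{17})$. We know of no earlier result giving infinitely many prime exponents for all totally real fields of any given degree $d\geq3$.

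Over $\Q$, the first case was proved for infinitely many $p$ by Adleman, Heath-Brown and Fouvry \cite{AHB}, \cite{Fouvry}. For criteria of a classical kind over other fields see \cite{HP}, \cite{Kraus}. Work of Kummer, Mirimanoff and Krasner shows that a first case solution over $\Q$ forces $p$ to divide a string of Bernoulli numbers $B_{p-3},B_{p-5},\dots$; see \cite{Ribenboim}. Only very recently has it been shown that this divisibility fails infinitely often. Matsusaka \cite{Matsusaka} proved that one of $B_{p-3},B_{p-5}$ is nonzero modulo $p$ for infinitely many $p$. Bachmann \cite{Bachmann} proved this for $B_{p-3}$ alone, and in \cite{Quarter} it is obtained for more than a quarter of the primes. Over fields of arbitrary degree we shall need many such numbers to be nonzero at the same time, and for almost all $p$.

\subsubsection*{New results.}

Our main theorem is the following.

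\begin{theorem}\label{thm main}
Let $K$ be a totally real field of degree $d$, and let $G$ be the Galois group of its normal closure over $\Q$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] The degree $d$ is not divisible by $3$.
\item[(b)] The group $G$ is doubly transitive on the $d$ embeddings of $K$.
\item[(c)] The degree $d$ is odd, and some prime of $K$ above $2$ has residue degree $1$ or ramification index prime to $3$.
\end{enumerate}
Then the primes $p$ for which (\ref{eqn Fermat}) has no solutions have lower density at least $1/(2|G|)$.
\end{theorem}

More precisely, there are no solutions for almost all $p$ in an explicit Chebotarev set. In case (a) this is the set of primes $p\equiv2\pmod3$ that split completely in $K$. Every cubic field satisfies (c), so we obtain the following.

\begin{corollary}
Fermat's Last Theorem holds for a positive proportion of prime exponents over every totally real field of degree at most $5$, over every totally real field of degree $d$ with Galois group $S_d$, and over every totally real field of odd discriminant whose degree is not divisible by $6$.
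\end{corollary}

The main step works for arbitrary number fields. Let $K$ have degree $d$, let $p$ be unramified in $K$, and let $(x,y,z)$ be a solution to (\ref{eqn Fermat}). Put $\lambda:=-x^p/z^p$. The $d$ embeddings $K\to\overline{\Q}_p$ give $d$ reductions of $\lambda$ in $\mathbb{P}^1(\overline{\F}_p)$. Discard those equal to $0$, $1$ or $\infty$. We call what remains the \emph{residual multiset} $T$ of the solution. A prime $\fp\mid p$ of residue degree $f$ contributes $f$ elements to $T$ if the solution is in the first case at $\fp$, and none otherwise.

\begin{theorem}\label{thm symmetry}
For every $d\geq1$ there is a set $\mathcal P_d$ of primes, of density one, with the following property. If $p\in\mathcal P_d$ and $K$ is a number field of degree $d$ unramified at $p$, then the residual multiset of every solution to (\ref{eqn Fermat}) is stable under $t\mapsto1/t$ and $t\mapsto1-t$.
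\end{theorem}

This in turn rests on a result about the sums
\[
\xi_n=\xi_n(p):=\sum_{j=1}^{p-1}\frac{(-1)^{j-1}}{j^n}\in\F_p.
\]
The substitution $j\mapsto p-j$ shows that $\xi_n=0$ for even $n$. For odd $n$ with $3\leq n\leq p-2$ one has the classical congruence $n\xi_n\equiv(2-2^{2-n})B_{p-n}\pmod p$, which we mention only for comparison with the literature.

\begin{theorem}\label{thm nonvanishing}
Let $a,b$ be integers with $a\geq16$ and $1\leq b<2a$. The set
\[
\mathcal E(a,b):=\{p : \xi_r(p)=0\text{ for all $r$ with }b<r\leq2a\}
\]
has upper density $O(b\log a/\sqrt a)$, with an absolute implied constant.
\end{theorem}

In particular, the primes dividing all of $B_{p-3},B_{p-5},\dots,B_{p-k}$ have upper density $O(\log k/\sqrt k)$. The proof of Theorem \ref{thm nonvanishing} adapts to characteristic $p$ a method that Fischler \cite{Fischler} developed for the real numbers $\zeta(3),\zeta(5),\dots$.

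\section{A modular approach to $x^p+y^p+z^p=0$}\label{sec modular}

In this section $K$ is totally real and ``large'' means large in terms of $K$. The arguments are standard; compare \cite{FS} and \cite[Section 2]{FK}. To a solution of (\ref{eqn Fermat}) we attach the Frey curve
\[
E:\ Y^2=X(X-x^p)(X+y^p),
\]
with mod-$p$ representation $\overline\rho_{E,p}$. Its $j$-invariant is that of the Legendre curve with parameter $\lambda$.

We use the following result \cite[Corollary 2.1, Theorems 6 and 7, Lemmas 3.2 and 3.3]{FS}, where Theorem 6 of that paper is applied over the normal closure of $K$. There are a finite set $S$ of primes of $K$, containing those above $2$, and a finite set $\mathcal F$ of Hilbert newforms over $K$ of parallel weight $2$, trivial character and level supported on $S$, such that for large $p$ every solution can be scaled to have these properties:
\begin{itemize}
\item $x,y,z$ are integral, and coprime outside $S$;
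\item $\overline\rho_{E,p}$ is irreducible, and $\overline\rho_{E,p}\simeq\overline\rho_{f,\varpi}$ for some $f\in\mathcal F$ and some prime $\varpi\mid p$ of the coefficient field of $f$.
\end{itemize}
We always scale solutions in this way. At a prime $\fq\notin S$ the curve $E$ then has good reduction if $\fq\nmid xyz$, and multiplicative reduction otherwise.

\begin{lemma}\label{lem first case}
For large $p$, every solution to (\ref{eqn Fermat}) is in the first case at every prime $\fp\mid p$ of residue degree $1$.
\end{lemma}

\begin{proof}
Remove from $\mathcal F$ the forms that occur for only finitely many $p$. Let $f$ be a remaining form and let $\fq\notin S$. For infinitely many exponents, $a_\fq(f)$ is congruent modulo the corresponding $\varpi$ either to the trace at $\fq$ of a Frey curve with good reduction at $\fq$, or to $\pm(\Norm(\fq)+1)$. These are even integers of bounded size, so $a_\fq(f)$ equals one of them. Hence
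\begin{equation}\label{eqn even}
a_\fq(f)\in2\Z\qquad\text{for all }\fq\notin S.
\end{equation}

Now let $p$ be large, so that $\fp\notin S$ and $K_\fp=\Q_p$. Suppose that $\fp\mid xyz$. Then $E$ has multiplicative reduction at $\fp$. So on a decomposition group at $\fp$ the semisimplification of $\overline\rho_{E,p}$ is $\epsilon\oplus\epsilon\chi$, where $\chi$ is the cyclotomic character and $\epsilon$ is unramified with $\epsilon^2=1$.

On the other hand, $\rho_{f,\varpi}$ is crystalline at $\fp$, with Hodge--Tate weights $0,1$ and Frobenius polynomial $X^2-a_\fp(f)X+p$; see \cite{Skinner}. By \cite{FL}, its reduction is locally irreducible if $\varpi\mid a_\fp(f)$. Otherwise the local semisimplification is $\psi\oplus\psi^{-1}\chi$, where $\psi$ is unramified and takes Frobenius to $a_\fp(f)$. It follows that $a_\fp(f)\equiv\pm1\pmod p$. Since $|a_\fp(f)|\leq2\sqrt p$ by \cite{Blasius}, we get $a_\fp(f)=\pm1$, which contradicts (\ref{eqn even}).
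\end{proof}

The next lemma is needed only for part (c) of Theorem \ref{thm main}.

\begin{lemma}\label{lem 1728}
Suppose that $K$ satisfies condition (c) of Theorem \ref{thm main}. For almost all primes $p\equiv3\pmod4$, no solution to (\ref{eqn Fermat}) has $\lambda\equiv-1$ modulo a prime $\fp\mid p$ of residue degree $1$.
\end{lemma}

\begin{proof}
Let $\fP\mid2$ be a prime as in (c). Since $d$ is odd, \cite[Theorem 9]{FS} applies unconditionally; see also \cite[Corollary 2.4]{FK}. It says that for large $p$ we have $\overline\rho_{E,p}\simeq\overline\rho_{E',p}$, where $E'$ belongs to a finite set of elliptic curves over $K$ with full $2$-torsion, and the $j$-invariant $j'$ of $E'$ satisfies $\ord_\fP(j')<0$ or $3\nmid\ord_\fP(j')$.

We claim that $E'$ does not have complex multiplication. Suppose that it does, by an order in the field $F$. Then $j'$ is integral, so $3\nmid\ord_\fP(j')$. Thus the discriminant of $E'$ has valuation prime to $3$ at $\fP$, and the finite image of inertia at $\fP$ on the $3$-adic Tate module has order divisible by $3$. An odd prime $\fq$ of good reduction that is inert in $KF$ has $a_\fq(E')=0$. Hence $4\mid\Norm(\fq)+1$, and $\fq$ is inert in $K(i)$. By Chebotarev's theorem $KF=K(i)$, and since $d$ is odd, $F=\Q(i)$. But over $KF$ inertia acts through roots of unity of $F$ \cite{ST}, so the image of inertia at $\fP$ is a $2$-group. This contradiction proves the claim.

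If $\lambda\equiv-1\pmod\fp$ and $p\equiv3\pmod4$, then $E$ reduces modulo $\fp$ to a curve with $j$-invariant $1728$, which is supersingular. So $\overline\rho_{E,p}$ is locally irreducible at $\fp$. Therefore $E'$ is also supersingular at $\fp$, that is, $a_\fp(E')=0$. For a curve without complex multiplication such primes have density zero \cite[Chapter IV]{Serre}.
\end{proof}

\section{Extra information from cyclotomic fields}\label{sec cyclotomic}

Now let $K$ be any number field. For $n\geq2$ and a finite multiset $T$ of elements different from $0,1$ in some field, put
\[
\phi_n(t):=\Bigl(t\frac{d}{dt}\Bigr)^{n-1}\frac{t}{1-t}\in\Z\Bigl[t,\frac1{1-t}\Bigr],\qquad \Phi_n(T):=\sum_{t\in T}\phi_n(t).
\]
We have $\phi_n(1/t)=(-1)^n\phi_n(t)$. So if $T$ is stable under inversion and the characteristic is not $2$, then $\Phi_n(T)=0$ for all odd $n$.

\subsection{Kummer's congruences.}

The following is Kummer's classical argument (see \cite{Ribenboim}), applied to a norm from $K(\zeta_p)$ to $\Q(\zeta_p)$. Taking the norm removes all dependence on the units and the class group of $K$.

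\begin{lemma}\label{lem Kummer}
Let $p$ be unramified in $K$, and let $T$ be the residual multiset of a solution to (\ref{eqn Fermat}). Then $\xi_n\Phi_n(T)=0$ for every odd $n$ with $3\leq n\leq p-2$.
\end{lemma}

\begin{proof}
Put $u:=-x/z$ and $v:=-y/z$, so that $u^p+v^p=1$ and $\lambda=u^p$. Let $\sigma$ run over the embeddings of $K$, and choose $c\in\Q^*$ such that
\[
F(X):=c\prod_\sigma(1-\sigma(u)X)
\]
is a primitive polynomial in $\Z[X]$. Let $\zeta$ be a primitive $p$-th root of unity. Then $F(\zeta)\neq0$, because $u^p\neq1$.

Let $w$ be a valuation of $\overline\Q$ above a prime $q\neq p$, with $w(q)=1$. By Gauss's lemma,
\[
w(F(\zeta))=\sum_\sigma\bigl(w(1-\zeta\sigma(u))-\min\{0,w(\sigma(u))\}\bigr).
\]
Only the set $A$ of those $\sigma$ with $w(1-\zeta\sigma(u))>0$ contributes. For $\sigma\in A$, the other factors of $\prod_{i=0}^{p-1}(1-\zeta^i\sigma(u))=\sigma(v)^p$ are units at $w$. Hence $w(F(\zeta))=p\,w\bigl(\prod_{\sigma\in A}\sigma(v)\bigr)$. The inertia group at $w$ fixes $\zeta$ and preserves $A$. It therefore fixes the last product, whose valuation is thus an integer. So $w(F(\zeta))\in p\Z$.

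Next we work in $\overline\Q_p$. Each $\sigma(u)$ lies in the maximal unramified extension of $\Q_p$, whose ring of integers we call $\mathcal O$. Up to a unit of $\mathcal O$, the number $F(\zeta)$ is the product of the factors $1-\zeta\sigma(u)$ with $\sigma(u)\in\mathcal O$ and the factors $\sigma(u)^{-1}-\zeta$ with $\sigma(u)\notin\mathcal O$. If $\sigma(u)$ reduces to $0$ or $\infty$, its factor is congruent modulo $p$ to $1$ or $-\zeta$. If $\sigma(u)$ reduces to $1$, then $p\mid\sigma(v)$, so $p^{p-1}\mid1-\sigma(u)$ and $(1-\zeta\sigma(u))/(1-\zeta)\equiv1\pmod p$. Let $r$ be the number of $\sigma$ of this last kind. The remaining reductions form a multiset that is stable under $t\mapsto t^p$, and so equals $T$.

We conclude that $\beta:=F(\zeta)/(1-\zeta)^r$ lies in $\Z[\zeta]$, is prime to $p$, generates the $p$-th power of an ideal, and satisfies
\begin{equation}\label{eqn beta}
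\beta\equiv c'\zeta^e\prod_{t\in T}(1-t\zeta)\pmod{p\mathcal O[\zeta]}
\end{equation}
for some $c'\in\overline\F_p^*$ and $e\in\Z$.

Let $\sigma_a$ be the automorphism $\zeta\mapsto\zeta^a$. By Stickelberger's theorem \cite[Chapter 6]{Washington}, the element $\Theta:=\sum_{p/2<a<p}\sigma_a^{-1}$ annihilates the class group of $\Q(\zeta)$. So
\begin{equation}\label{eqn Stickelberger}
\beta^\Theta=\zeta^{e'}\varepsilon\gamma^p,
\end{equation}
where $\varepsilon$ is a real unit and $\gamma\in\Z[\zeta]$ is prime to $p$.

Identify $\mathcal O[\zeta]/(p)$ with $\overline\F_p[X]/(X^{p-1})$ by sending $\zeta$ to the truncated series $e^X$. Then $\sigma_a$ becomes $X\mapsto aX$. For a unit $g$ of this ring let $\ell_n(g)$ be the $(n-1)$-st derivative of $g'/g$ at $0$. This is well defined because $n\leq p-2$. The map $\ell_n$ is a homomorphism to $\overline\F_p$, and $\ell_n(\sigma_ag)=a^n\ell_n(g)$. It kills constants, $\zeta$ and $p$-th powers. Since $n$ is odd, it also kills $\varepsilon$. Now (\ref{eqn beta}) gives $\ell_n(\beta)=-\Phi_n(T)$, and (\ref{eqn Stickelberger}) gives
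\[
\Phi_n(T)\sum_{p/2<a<p}a^{-n}=0.
\]
Finally, $\sum_{j=1}^{p-1}j^{-n}=0$ in $\F_p$, so
\[
\xi_n=-2\sum_{0<a<p/2}(2a)^{-n}=2^{1-n}\sum_{p/2<a<p}a^{-n}.\qedhere
\]
\end{proof}

\subsection{The zeros of $\Phi_n$.}

Theorem \ref{thm nonvanishing} will provide only a thin sequence of indices $n$ with $\xi_n\neq0$. We now show that in characteristic zero the odd indices with $\Phi_n(T)=0$ are thinner still, unless $T$ is stable under inversion. The argument is in the style of the Skolem--Mahler--Lech theorem.

\begin{lemma}\label{lem sparse}
Let $T$ be a finite multiset in $\overline\Q\setminus\{0,1\}$ that is not stable under inversion. Then the number of odd $n$ with $3\leq n\leq N$ and $\Phi_n(T)=0$ is $o(\log\log N)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Choose an odd prime $\ell$ and an embedding $\overline\Q\to\C_\ell$ such that $t$ and $1-t$ are units for all $t\in T$, and such that no product or quotient of two elements of $T$ is a primitive $\ell$-th root of unity. As in \cite{Koblitz}, the formula
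\[
\mu(a+\ell^k\Z_\ell):=\sum_{t\in T}\frac{t^a}{1-t^{\ell^k}}\qquad(0\leq a<\ell^k)
\]
defines a measure on $\Z_\ell$ with integral values. Apply $(t\,d/dt)^{n-1}$ to the identity $(1-t)^{-1}=\sum_{a<\ell^k}t^a/(1-t^{\ell^k})$ and reduce modulo $\ell^k$. This shows that $\int_{\Z_\ell}x^{n-1}d\mu=\Phi_n(T)$ for $n\geq2$. In the same way, $\int_{\ell\Z_\ell}x^{n-1}d\mu=\ell^{n-1}\sum_{t\in T}\phi_n(t^\ell)$.

Fix an odd $n_0\geq3$. It suffices to count the $n\geq n_0$ with $n\equiv n_0\pmod{\ell-1}$. Write $x\in\Z_\ell^*$ as $[x]\langle x\rangle$ with $[x]^{\ell-1}=1$ and $\langle x\rangle\equiv1\pmod\ell$. The function
\[
g(s):=\int_{\Z_\ell^*}[x]^{n_0-1}\langle x\rangle^{s-1}d\mu
\]
is given by a power series converging on the closed unit disc. For the $n$ under consideration,
\begin{equation}\label{eqn interpolation}
g(n)=\Phi_n(T)-\ell^{n-1}\sum_{t\in T}\phi_n(t^\ell).
\end{equation}

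We claim that $g\neq0$. Embed $\overline\Q$ in $\C$ as well. The partial fraction expansion of $te^X/(1-te^X)$ gives $\phi_n(t)=(n-1)!\sum_{te^w=1}w^{-n}$. So the right-hand side of (\ref{eqn interpolation}) equals $(n-1)!\sum_{w\in\C^*}\nu(w)w^{-n}$, where
\[
\nu(w):=\#\{t\in T: te^w=1\}-\frac1\ell\,\#\{t\in T:(te^w)^\ell=1\}.
\]
If $g=0$, then the meromorphic function $\sum_w\nu(w)w^{-n_0}/(1-Xw^{1-\ell})$ of $X$ has vanishing Taylor series. Taking residues, we find
\[
\sum_{\eta^{\ell-1}=1}\eta^{-n_0}\nu(\eta w)=0\qquad\text{for all }w\in\C^*.
\]
The function $\nu$ has period $2\pi i$ and is supported in a vertical strip. Replace $w$ by $w+2\pi ik$ with $k$ large. Only $\eta=\pm1$ can then contribute, so $\nu(w)=\nu(-w)$. For $t\in T$ and $e^w=1/t$, our choice of $\ell$ shows that $\nu(w)$ and $\nu(-w)$ are $1-1/\ell$ times the multiplicities of $t$ and $1/t$ in $T$. So $T$ is stable under inversion, a contradiction. This proves the claim.

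By Weierstrass preparation there are $c>0$ and $s_1,\dots,s_e\in\C_\ell$ such that $|g(s)|_\ell=c\prod_i|s-s_i|_\ell$ on $\Z_\ell$. If $\Phi_n(T)=0$, then $|g(n)|_\ell\leq\ell^{1-n}$ by (\ref{eqn interpolation}). For $e=0$ this bounds $n$. Otherwise $|n-s_i|_\ell\ll\ell^{-n/e}$ for some $i$. If $n<n'$ are two such indices with the same $i$, then $|n'-n|_\ell\ll\ell^{-n/e}$, and so $n'\gg\ell^{n/e}$. Hence the indices fall into finitely many sequences, in each of which every term is at least exponential in the previous one. The lemma follows.
\end{proof}

\section{Nonvanishing modulo $p$}\label{sec nonvanishing}

Here we prove Theorem \ref{thm nonvanishing}. The Fermat equation plays no role, and $y,z$ now denote variables. We shall construct a nonzero integer of size $\exp(O(bn\log a))$ that is divisible by every prime of $\mathcal E(a,b)$ between $3n$ and about $n\sqrt a$.

Several ingredients are taken from \cite{Fischler}: the use of Siegel's lemma at $z=1$, the bound for the denominators, and the family of linear forms obtained by shifting the weights and differentiating at $z=-1$. There the linear forms are small real numbers, whereas here they vanish modulo many primes. The zero estimate is a case of Shidlovsky's lemma, proved by the Wronskian argument of \cite{BB}, \cite{Fischler}. We give all details.

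Fix $a,b$ as in the theorem. Let $n>6(a+1)$ be an integer, and put
\[
\omega:=\lfloor\sqrt a\rfloor,\qquad L:=\omega n,\qquad \theta:=z\frac{d}{dz}.
\]
Implied constants in bounds of the form $\exp(O(\cdot))$ are absolute.

\subsection{The auxiliary functions.}

Near $z=-1$ put $y:=\log(-z)$, with $y(-1)=0$. Define functions $g_m$ there by $g_0:=1$ and
\[
\theta g_1=\frac{z+1}{z-1},\qquad \theta g_m=g_{m-1}\quad(m\geq2),\qquad g_m(-1)=0\quad(m\geq1).
\]
For $\eta=(\eta_1,\dots,\eta_b)$ put
\[
g_m^\eta:=g_m+\sum_{r=1}^{\min\{b,m\}}\eta_r\frac{y^{m-r}}{(m-r)!}.
\]
These functions satisfy the same differential equations. For $m\geq1$ their value at $-1$ is $\eta_m$ if $m\leq b$, and $0$ otherwise.

At the points $z=\pm1$ we use the local parameter $X$ given by $z=\pm(1-2X)$. Let
\[
D_k:=\prod_{j=1}^{2a}\mathrm{lcm}(1,2,\dots,\lfloor k/j\rfloor).
\]
Then $D_k\mid D_{k+1}$, no prime larger than $k$ divides $D_k$, and $D_k=\exp(O(k\log a))$ by Chebyshev's estimate.

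\begin{lemma}\label{lem denominators}
Let $0\leq j\leq n$ and $0\leq m\leq2a$. Expand $z^j(\log z)^m/m!$ at $1$, and expand $z^jy^m/m!$ and $z^jg_m$ at $-1$. In each case the coefficient of $X^k$ lies in $D_k^{-1}\Z$ and has absolute value at most $2^n8^k$.
\end{lemma}

\begin{proof}
Apart from the factor $z^j$, each series is obtained from $1$ or from $X/(X-1)$ by applying $m$ times the operator
\[
f\longmapsto\int_0^X\frac{-2f\,dX}{1-2X}.
\]
So the coefficient of $X^k$ is a $\Z$-linear combination of numbers $1/(k_1\cdots k_m)$ with $1\leq k_1<\dots<k_m\leq k$. As the $k_i$ are distinct, for every prime $q$ we have
\[
\ord_q(k_1\cdots k_m)\leq\sum_{e\geq1}\min\{2a,\lfloor k/q^e\rfloor\}=\ord_q(D_k).
\]
On the disc $|X|\leq1/8$ both initial functions are bounded by $1$, the operator does not increase the maximum, and $|z|\leq2$. Cauchy's inequality gives the bound.
\end{proof}

We look for polynomials $P_0,\dots,P_a\in\Z[z]$ of degree at most $n$, not all zero, such that $W(z,w):=\sum_{i=0}^aP_i(z)w^i/i!$ satisfies
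\begin{equation}\label{eqn Siegel}
\ord_{z=1}W(z,\log z)\geq L.
\end{equation}
By Lemma \ref{lem denominators} this amounts to $L$ linear equations in $N:=(a+1)(n+1)$ unknowns, with integer coefficients bounded by $H=\exp(O(L\log a))$. Siegel's lemma gives a nonzero solution bounded by $(NH)^{L/(N-L)}$, and $L/(N-L)\leq2/\omega$. So we can fix such $P_i$ with coefficients bounded by $\exp(O(n\log a))$. Since $L>n$, some $P_i$ with $i\geq1$ is nonzero. We shall use the identity
\begin{equation}\label{eqn shift}
\sum_{i=0}^a\binom{i+s}{s}P_i(z)\frac{w^{i+s}}{(i+s)!}=\frac{w^s}{s!}W(z,w).
\end{equation}

For $0\leq s\leq a$ put
\[
F_s^\eta:=\sum_{i=0}^a\binom{i+s}{s}P_i\,g_{i+s}^\eta.
\]
For $n\leq k<3n$, write $D_{3n}$ times the coefficient of $X^k$ in $F_s^\eta$ as
\[
c_0(s,k)+c_1(s,k)\eta_1+\dots+c_b(s,k)\eta_b.
\]
By Lemma \ref{lem denominators} and $n>a$, the $c_r(s,k)$ are integers bounded by $\exp(O(n\log a))$. We regard $c_0,\dots,c_b$ as column vectors, indexed by the pairs $(s,k)$.

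\subsection{Reduction modulo $p$.}

\begin{lemma}\label{lem mod p}
Let $p\in\mathcal E(a,b)$ with $3n<p\leq L$. Then $c_0+\xi_1c_1+\dots+\xi_bc_b=0$ over $\F_p$.
\end{lemma}

\begin{proof}
Define polynomials over $\F_p$ by $\Lambda_0:=1$ and
\[
\Lambda_m:=-\sum_{j=1}^{p-1}\frac{z^j}{j^m}\qquad(1\leq m\leq2a).
\]
They satisfy $\theta\Lambda_m=\Lambda_{m-1}$ for $m\geq2$, and
\[
\theta\Lambda_1=1-\frac{z^p-1}{z-1}=1-(z-1)^{p-1}.
\]
For $m\geq1$ we have $\Lambda_m(-1)=\xi_m$, and $\Lambda_m(1)=0$ because $2a<p-1$.

The series of Lemma \ref{lem denominators} can be reduced modulo $(p,X^p)$. A power series over $\F_p$ is determined modulo $X^p$ by its constant term and by its derivative modulo $X^{p-1}$. Now $\theta\Lambda_1\equiv1$ modulo $(z-1)^{p-1}$, and $\theta\Lambda_1\equiv(z+1)/(z-1)$ modulo $z^p+1=(z+1)^p$. So induction on $m$ gives
\[
\Lambda_m\equiv\frac{(\log z)^m}{m!}\pmod{(z-1)^p},\qquad \Lambda_m\equiv g_m^\xi\pmod{(z+1)^p}
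\]
for $0\leq m\leq2a$, where $\xi:=(\xi_1,\dots,\xi_b)$. The second congruence uses $p\in\mathcal E(a,b)$.

Consider the polynomial $R_s:=\sum_i\binom{i+s}{s}P_i\Lambda_{i+s}\in\F_p[z]$, which has degree less than $n+p$. By the first congruence, (\ref{eqn shift}), (\ref{eqn Siegel}) and $p\leq L$, it is divisible by $(z-1)^p=z^p-1$. Write $R_s=(z^p-1)Q$ with $\deg Q<n$. The second congruence now gives
\[
F_s^\xi\equiv R_s\equiv-2Q\pmod{(z+1)^p}.
\]
Hence the coefficient of $X^k$ in $F_s^\xi$ vanishes for $n\leq k<p$.
\end{proof}

\subsection{A zero estimate.}

\begin{lemma}\label{lem zero}
Over $\Q$, the vector $c_0$ is not a linear combination of $c_1,\dots,c_b$.
\end{lemma}

\begin{proof}
Suppose otherwise. Then there are $\eta\in\Q^b$ and polynomials $Q_0,\dots,Q_a$ of degree less than $n$ such that every $F_s^\eta-Q_s$ vanishes to order at least $3n$ at $-1$. With a new variable $U$, define $h_0,\dots,h_a$ by
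\[
\mathcal H:=\sum_{s=0}^ah_sU^s\equiv e^{-Uy}\sum_{s=0}^a(F_s^\eta-Q_s)U^s\pmod{U^{a+1}}.
\]
Each $h_s$ also vanishes to order at least $3n$ at $-1$.

We first show that the $h_s$ are linearly independent over $\C$. In terms of $y$ we have $z=-e^y$ and
\[
g_m=\int_0^y\frac{(y-x)^{m-1}}{(m-1)!}\tanh(x/2)\,dx\qquad(m\geq1).
\]
A loop in the $y$-plane around $y_k:=(2k+1)\pi i$ leaves $y$ and $z$ unchanged, and adds $4\pi i(y-y_k)^{m-1}/(m-1)!$ to $g_m^\eta$. A relation $\sum_{m\geq0}A_mg_m^\eta=0$ with $A_m\in\C[y,z]$ therefore gives $\sum_{m\geq1}A_m(y-y_k)^{m-1}/(m-1)!=0$ for all $k\in\Z$. This forces all $A_m$ to vanish. So the $g_m^\eta$ are linearly independent over $\C[y,z]$. Let $i_0\geq1$ be the largest index with $P_{i_0}\neq0$. Then $h_s$ is a $\C[y,z]$-linear combination of $g_0^\eta,\dots,g_{i_0+s}^\eta$ whose last coefficient is $\binom{i_0+s}{s}P_{i_0}\neq0$. The independence of the $h_s$ follows.

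Next, continue analytically along a loop in $\C\setminus\{0,1\}$ based at $z=-1$. This replaces $y$ by $y+c$ for a constant $c$. By the differential equations, it adds to $g_m^\eta$ the function $\sum_{r=1}^m\kappa_ry^{m-r}/(m-r)!$, with constants $\kappa_r$ independent of $m$. Write $\partial:=\partial/\partial w$. By (\ref{eqn shift}), the sum $\sum_sF_s^\eta U^s$ increases by $\sum_r\kappa_r\partial^r(e^{Uw}W)|_{w=y}$. So, modulo $U^{a+1}$, the loop replaces $\mathcal H$ by
\[
e^{-Uc}\Bigl(\mathcal H+\sum_{r=1}^{2a}\kappa_r\bigl((U+\partial)^rW\bigr)(z,y)\Bigr).
\]
Consequently each function in the list
\[
(\partial^aW)(z,y),\ \dots,\ (\partial W)(z,y),\ W(z,y),\ h_0,\ \dots,\ h_a
\]
changes by a linear combination of those before it. Their span $V$ is thus stable under monodromy, which acts on it unipotently. Its dimension $q$ is at most $2a+2$.

Choose a basis $f_1,\dots,f_q$ of $V$ containing $h_0,\dots,h_a$, and let $\Omega:=\det(\theta^{i-1}f_j)$. This Wronskian is nonzero. By unipotence it is single-valued and holomorphic on $\C\setminus\{0,1\}$. Every entry is a linear combination of functions
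\[
z^jy^lg_m\quad\text{and}\quad z^jy^l\,\theta^r\Bigl(\frac{z+1}{z-1}\Bigr),\qquad 0\leq j\leq n,\quad 0\leq r<q.
\]
On a slit plane, these grow at most like a power of $|\log z|$ near $0$, at most like $|z-1|^{-q}$ near $1$, and at most like $|z|^n$ times a power of $|\log z|$ near $\infty$. Hence $(z-1)^{q^2}\Omega$ is a polynomial of degree at most $qn+q^2$. It vanishes to order at least $(a+1)(3n-q)$ at $-1$, so
\[
(a+1)(3n-q)\leq qn+q^2.
\]
With $q\leq2a+2$ this gives $n\leq6(a+1)$, contrary to our choice of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm nonvanishing}]
Let $\rho\leq b$ be the rank of $(c_1,\dots,c_b)$ over $\Q$. By Lemma \ref{lem zero} the matrix $(c_0,\dots,c_b)$ has a nonzero minor $\Delta$ of order $\rho+1$, and $|\Delta|\leq\exp(O(bn\log a))$. By Lemma \ref{lem mod p}, this matrix has rank at most $\rho$ modulo every $p\in\mathcal E(a,b)$ with $3n<p\leq\omega n$. All these primes divide $\Delta$. Therefore
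\[
\#\{p\in\mathcal E(a,b):p\leq\omega n\}\leq\pi(3n)+\frac{\log|\Delta|}{\log n}=O\Bigl(\frac{bn\log a}{\log n}\Bigr).
\]
Divide by $\pi(\omega n)\sim\omega n/\log n$ and let $n\to\infty$.
\end{proof}

\section{Combining the information}\label{sec combining}

\subsection{Arbitrary number fields.}

\begin{proof}[Proof of Theorem \ref{thm symmetry}]
Let $\mathcal P_d$ be the set of primes $p\geq5$ such that, for every field $K$ of degree $d$ unramified at $p$, the residual multiset of every solution is stable under inversion. Interchanging $x$ and $y$ replaces $T$ by $1-T$. So for $p\in\mathcal P_d$ the multiset $T$ is also stable under $t\mapsto t/(t-1)$. The two involutions generate a group of order $6$ that contains $t\mapsto1-t$. It remains to show that $\mathcal P_d$ has density one.

Put $b_0:=2$ and $b_{j+1}:=2b_j^4$. Let $N_j$ be the set of odd integers in $(b_j,b_{j+1}]$, and let $\mathcal E_j:=\mathcal E(b_j^4,b_j)$. By Theorem \ref{thm nonvanishing}, $\mathcal E_j$ has upper density $O(\log b_j/b_j)$. If $p\notin\mathcal E_j$, then $\xi_n(p)\neq0$ for some $n\in N_j$.

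Fix $J\geq0$. Call a finite sequence $(n_J,\dots,n_{J'})$ with $n_j\in N_j$ \emph{sufficient} if the following holds for all large $p$: every multiset $T$ of at most $d$ elements of $\overline\F_p\setminus\{0,1\}$ with $\Phi_{n_J}(T)=\dots=\Phi_{n_{J'}}(T)=0$ is stable under inversion.

We claim that every infinite sequence $(n_j)_{j\geq J}$ with $n_j\in N_j$ has a sufficient initial segment. For $1\leq r\leq d$, consider the ring
\[
R:=\Z\Bigl[t_1,\dots,t_r,\ \prod_i\frac{1}{t_i(1-t_i)}\Bigr]
\]
and its ideal $I$ generated by the elements $\sum_i\phi_{n_j}(t_i)$ for $j\geq J$. Since $\log b_j=O(4^j)$, the sequence has $\gg\log\log N$ terms up to $N$ for large $N$. By Lemma \ref{lem sparse}, every zero of $I$ over $\overline\Q$ is therefore a multiset stable under inversion. In other words, every coefficient $\delta$ of
\[
\prod_i(X-t_i)-\prod_i(X-t_i^{-1})\in R[X]
\]
vanishes at all such zeros. By the Nullstellensatz, $M\delta^e\in I$ for some positive integers $M$ and $e$. There are finitely many $r$ and $\delta$, and each of these relations involves finitely many generators of $I$. Reducing the relations modulo a large prime proves the claim.

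The sets $N_j$ are finite. By K\H{o}nig's lemma there is thus a $J'$ such that all of the finitely many sequences in $N_J\times\dots\times N_{J'}$ are sufficient. Let $p$ be large and outside $\mathcal E_J\cup\dots\cup\mathcal E_{J'}$. For $J\leq j\leq J'$ choose $n_j\in N_j$ with $\xi_{n_j}(p)\neq0$. By Lemma \ref{lem Kummer}, every residual multiset satisfies $\Phi_{n_j}(T)=0$ for these $j$. Hence $p\in\mathcal P_d$.

So the complement of $\mathcal P_d$ has upper density $O\bigl(\sum_{j\geq J}\log b_j/b_j\bigr)$. Letting $J\to\infty$ completes the proof.
\end{proof}

\begin{lemma}\label{lem thirds}
Let $K$ have degree $d$. Let $p\in\mathcal P_d$ be unramified in $K$, with $p\equiv2\pmod3$. Suppose that (\ref{eqn Fermat}) has a solution that is in the first case at every prime above $p$ of residue degree $1$. Then there are three disjoint sets of primes of $K$ above $p$, all with the same sum of residue degrees, whose union contains every prime above $p$ of residue degree $1$.
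\end{lemma}

\begin{proof}
The map $\tau(t):=1/(1-t)$ has order $3$. It acts freely on $\F_p\setminus\{0,1\}$, because $t^2-t+1$ has no root in $\F_p$. Let $A$ be a set of representatives for the orbits. For $j=0,1,2$, take the set of $\fp\mid p$ such that $\lambda$ reduces modulo $\fp$ to an element of $\tau^jA$. The sum of the residue degrees over this set is the number of elements of $T$ in $\tau^jA$. By Theorem \ref{thm symmetry} this number does not depend on $j$.
\end{proof}

For completely split primes this already gives a result that does not require $K$ to be totally real.

\begin{corollary}\label{cor first case}
Let $K$ be a number field of degree prime to $3$. For almost all primes $p\equiv2\pmod3$ that split completely in $K$, no solution to (\ref{eqn Fermat}) is in the first case at every prime above $p$.
\end{corollary}

\subsection{Totally real fields.}

\begin{proof}[Proof of Theorem \ref{thm main}]
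The normal closure of $K$ is totally real, so it contains neither $\sqrt{-3}$ nor $\sqrt{-1}$. By Chebotarev's theorem, the primes $p\equiv2\pmod3$ with Frobenius in a given conjugacy class of $G$ have density at least $1/(2|G|)$. The same holds for the primes $p\equiv3\pmod4$. In each case we show that (\ref{eqn Fermat}) has no solutions for almost all primes in one such set. We may assume that $p$ is large and lies in $\mathcal P_d$.

(a) Take $p\equiv2\pmod3$ completely split in $K$, and combine Lemma \ref{lem first case} with Corollary \ref{cor first case}.

(b) By (a) we may assume $d\geq3$. The stabilizer of one embedding acts transitively on the other $d-1$. By \cite{FeKaSc}, a finite group acting transitively on at least two points has an element of prime power order without fixed points. So for some prime $\ell$ there is an element of $G$ that fixes exactly one embedding and whose other cycles have lengths divisible by $\ell$. Take $p\equiv2\pmod3$ with Frobenius conjugate to this element. Exactly one prime above $p$ has residue degree $1$, and all other residue degrees are divisible by $\ell$. If there were a solution, Lemma \ref{lem first case} would allow us to apply Lemma \ref{lem thirds}. But one of the three sums is then congruent to $1$ modulo $\ell$ and the other two are congruent to $0$, so they are not equal.

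(c) Take $p\equiv3\pmod4$ completely split in $K$, and suppose that there is a solution. By Lemma \ref{lem first case} its residual multiset $T$ has $d$ elements, and by Theorem \ref{thm symmetry} it is stable under inversion. Since $d$ is odd and $1\notin T$, we have $-1\in T$. By Lemma \ref{lem 1728} this happens only for a set of $p$ of density zero.
\end{proof}

\begin{remark}
Theorem \ref{thm main} does not prove the asymptotic Fermat conjecture, and it does not cover every totally real field. For a Galois field of degree divisible by $6$, the multiset $T$ at a completely split prime could be a union of free orbits of the group generated by $t\mapsto1/t$ and $t\mapsto1-t$. Lemma \ref{lem Kummer} then gives no information. Symmetric multisets do occur over other fields: the solution $(1,\zeta_3,\zeta_3^2)$ over $\Q(\sqrt{-3})$ has $T=\{-\zeta_3,-\zeta_3^2\}$.
\end{remark}

\end{document}
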